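\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\vr}{\varrho}
\newcommand{\ov}{\overline}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esup}{ess\,sup}

\title{\bf Sharp regularity of the gradient for Aronsson's equations with H\"older coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study absolute minimizers $u$ of $\|\langle A(x)Du,Du\rangle\|_{L^\infty}$ for a uniformly elliptic matrix $A\in C^{0,\beta}$. In the plane, all of them belong to $C^{1,\gamma}_{\rm loc}$ if and only if $\gamma\le\min\{\beta/2,1/3\}$ and $(\beta,\gamma)\ne(2/3,1/3)$. In each dimension $n\ge3$ the optimal exponent is $\beta/2$ for all small $\beta$. When $A\in C^1$, the results apply to viscosity solutions of the Aronsson equation. This sharpens the differentiability theorem of Siljander, Wang and Zhou and answers their question on $C^1$ coefficients.
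\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$ be open, $n\ge2$, and let $A$ be a continuous field of symmetric matrices with
\[
L^{-1}|p|^2\le H(x,p):=\langle A(x)p,p\rangle\le L|p|^2,\qquad x\in\Omega,\ p\in\R^n.
\]
A locally Lipschitz function $u$ is an \emph{absolute minimizer} if
\[
\esup_U H(x,Du)\le\esup_U H(x,D\phi)
\]
whenever $U\Subset\Omega$ is open and $\phi$ is Lipschitz with $\phi=u$ on $\partial U$. For $A\in C^1$ the associated Aronsson equation is
\begin{equation}\label{aron}
\mathcal A_H[u]:=\langle D_x(H(x,Du)),D_pH(x,Du)\rangle=0.
\end{equation}
Siljander, Wang and Zhou \cite{SWZ} proved that viscosity solutions of \eqref{aron} are differentiable everywhere if $A\in C^{1,1}$, and asked whether $A\in C^1$ suffices. We determine how much regularity passes from $A$ to $u$. Throughout, $0<\beta\le1$.

\begin{thm}\label{T1}
Let $n=2$ and $A\in C^{0,\beta}(\Omega)$. Every absolute minimizer $u$ is of class $C^1$, and on compact subsets of $\Omega$
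\[
|Du(x)-Du(y)|\le C\mu(|x-y|),\qquad
\mu(r)=\begin{cases}r^{\beta/2},&\beta<2/3,\\ r^{1/3}\log^q(2+1/r),&\beta=2/3,\\ r^{1/3},&\beta>2/3,\end{cases}
\]
where $q$ is an absolute constant.
\end{thm}

\begin{thm}\label{T2}
For each $n\ge3$ there is $\alpha_n>0$ such that, if $A\in C^{0,\beta}(\Omega)$, every absolute minimizer belongs to $C^{1,\gamma}_{\rm loc}(\Omega)$ whenever $0<\gamma\le\beta/2$ and $\gamma<\alpha_n$.
\end{thm}

The constants depend only on the exponents, $n$, $L$, $[A]_{C^{0,\beta}}$, $\osc u$, and the sets involved.

\begin{cor}\label{C1}
If $A\in C^1(\Omega)$, every viscosity solution of \eqref{aron} is locally $C^{1,1/3}$ for $n=2$, and locally $C^{1,\gamma}$ for all $\gamma<\min\{\alpha_n,1/2\}$ for $n\ge3$.
\end{cor}

Aronsson's solution $|x_1|^{4/3}-|x_2|^{4/3}$ for $A=I$ \cite{A2} excludes exponents above $1/3$. The other restrictions are necessary too.

\begin{thm}\label{T3}
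In every dimension $n\ge2$ there are, near the origin,
\begin{itemize}
\item[(i)] for each $\beta$, a matrix $A\in C^{0,\beta}$ and an absolute minimizer which is not $C^{1,\gamma}$ for any $\gamma>\beta/2$;
\item[(ii)] a matrix $A\in C^{0,2/3}$ and an absolute minimizer with $|Du(re_1)-Du(0)|\ge c\,r^{1/3}\log^{1/3}(1/r)$ for small $r>0$.
\end{itemize}
\end{thm}

Thus the H\"older scale is completely settled for $n=2$, and it is settled for $\beta<2\alpha_n$ when $n\ge3$. Section 5 also shows that ellipticity cannot be replaced by H\"ormander's condition, even for differentiability. We do not find the best power $q$. Nor do we prove that one may take $\alpha_n=1/3$, which is open even for $A=I$.

For $A=I$, equation \eqref{aron} is the infinity Laplace equation $\Delta_\infty u=0$ of Aronsson \cite{A1}. Its viscosity theory is due to Jensen \cite{J} and Crandall--Evans--Gariepy \cite{CEG}. In the plane, Savin \cite{S} proved $C^1$ regularity, Evans--Savin \cite{ES} proved $C^{1,\alpha}$ regularity, and Xu \cite{X} recently reached the exponent $1/3$; see also \cite{Br,STU}. In higher dimensions, Evans--Smart \cite{ESm} proved everywhere differentiability, and a recent preprint of OpenAI \cite{O} proves a $C^{1,\alpha}$ estimate. Nystr\"om \cite{N} obtained such an estimate uniformly for $p$-harmonic functions, $p\ge2$. Convex Hamiltonians independent of $x$ are treated in \cite{PMZ,PWZ}. For continuous $A$, Koskela--Shanmugalingam--Zhou \cite{KSZ} proved that blow-ups are linear.

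Our proofs compare $u$ with infinity harmonic functions on thin ellipsoids, using the anisotropic scaling of \cite{ES}. There are two main points. First, after a change of variables, the error depends on the oscillation of $A$ \emph{across} the ellipsoid only. This produces the exponent $\beta/2$. Second, an iteration at the endpoint $1/3$ cannot afford to lose a constant at each scale. We avoid this loss by a Rouch\'e-type lemma that compares a planar solution with Aronsson's solutions and has constant exactly one.

\section{Preliminaries}

Let $g=A^{-1}$, and let $d_g$ be the distance of this Riemannian metric. Our statements are local, so we may restrict $A$ to a subdomain and extend it to $\R^n$ as convenient. A continuous function $u$ is an absolute minimizer if and only if it satisfies \emph{comparison with cones}: for all open $V\Subset\Omega$, $x_0\notin V$ and $S\ge0$, the functions $\pm u-Sd_g(x_0,\cdot)$ attain their maxima over $\ov V$ on $\partial V$; see \cite{CD,KSZ}. In particular, the Lipschitz constant of $u$ in $B_{r/2}$ is at most $Cr^{-1}\osc_{B_r}u$.

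The next lemma reduces Corollary \ref{C1} to Theorems \ref{T1} and \ref{T2}.

\begin{lem}
If $A\in C^1$, viscosity solutions of \eqref{aron} are locally absolute minimizers.
\end{lem}

\begin{proof}
We may assume that $A\in C^1(\R^n)$ is constant outside a compact set. Its mollifications $A_j$ at scale $1/j$ satisfy $|A_j-A|\le C/j$, $|D^2A_j|\le Cj$, and $DA_j\to DA$ uniformly. Let $d_j$ be the corresponding distances.

Since $-u$ is also a solution, suppose that comparison with cones fails for $u$. Then there is $f(t)=S't-\sigma t^2$, with $\sigma>0$ and $f'>0$ on the relevant range, such that for large $j$ the function $u-f(d_j(x_0,\cdot))$ has a maximum point $x_j$ in a fixed compact subset of $V$. Move the vertex halfway along a minimizing geodesic to $x_j$. This gives a smooth function $\phi$ touching $d_j(x_0,\cdot)$ from above at $x_j$, with $\langle A_jD\phi,D\phi\rangle=1$. The curvature is $O(j)$ and the Christoffel symbols are bounded, so Hessian comparison gives $D^2\phi(x_j)\le C\sqrt j\,I$.

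Put $p=D\phi(x_j)$ and $e=(A-A_j)p$. Differentiating the eikonal equation gives $2(D^2\phi\,A_jp)_k=-\langle\partial_kA_jp,p\rangle$. Hence, at $x_j$,
\[
\mathcal A_H[\phi]=4\langle D^2\phi\,e,e\rangle+o(1)\le o(1).
\]
So $\mathcal A_H[f(\phi)]=f'^3\mathcal A_H[\phi]+4f'^2f''H(x_j,p)^2<0$ for large $j$, a contradiction.
\end{proof}

We use the following known results. Part (a) is needed only for $n=2$, and parts (b), (c) only for $n\ge3$.

\begin{thm}\label{known}
{\rm(a)} Let $v$ be infinity harmonic near the closure of an ellipse $E\subset\R^2$, and let $v_p$ be $p$-harmonic in $E$ with the same boundary values. Then $v_p\to v$ in $C^1_{\rm loc}(E)$ as $p\to\infty$ {\rm(\cite{X}; this also follows from \cite{J} and \cite[Theorem 1.1]{N})}. Moreover $Dv_p\in W^{1,2}_{\rm loc}$, and $v_p$ is either constant or smooth outside its critical points, which are isolated {\rm\cite{BI,M}}.

{\rm(b) \cite[Theorem 1.1]{O}} For $n\ge3$ there are $\alpha_0\in(0,1/3]$ and $C$ such that $\|Dv\|_{C^{0,\alpha_0}(B_{1/2})}\le C\osc_{B_1}v$ for every infinity harmonic $v$ in $B_1$.

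{\rm(c) \cite[Theorem 3.1]{O}} Let $w(y,t)$ be a continuous viscosity solution in $\R^{n-1}\times\R$ of
\begin{equation}\label{limit}
\langle D^2w\,(D_yw,1),(D_yw,1)\rangle=0.
\end{equation}
Suppose there is $C_0$ such that, for each point $z$ and each $R>0$, some $(p,q)\in\R^{n-1}\times\R$ satisfies
\[
|w(z+(y,t))-w(z)-p\cdot y-qt|\le C_0R\quad\text{for } |t|\le R,\ |y-pt|\le R.
\]
Then $w$ is affine.
\end{thm}

Next we introduce ellipsoids adapted to a slope $P\in\R^n$ and a tolerance $\la>0$. Define the norm and its dual
\[
|x|_{P,\la}^2=|x|^2-\frac{(P\cdot x)^2}{|P|^2+\la^2},\qquad
(|Z|^*_{P,\la})^2=|Z|^2+\frac{(P\cdot Z)^2}{\la^2},
\]
and let $E(P,\la,d)=\{|x|_{P,\la}<d\}$. This ellipsoid contains $B_d$. Its semiaxis along $P$ is $d/\de$, where $\de=\la(|P|^2+\la^2)^{-1/2}$. For $\la\le\Lambda$,
\begin{equation}\label{norms}
|x|_{P,\la}\le|x|_{P,\Lambda}\le\frac\Lambda\la|x|_{P,\la},\qquad
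|x|_{Q,\la}\le\Big(1+\frac{|P-Q|}\la\Big)|x|_{P,\la};
\end{equation}
the last inequality is immediate for the dual norms. Slopes are compared in the metric
\[
\vr(P,Q)=|P-Q|+\big||P|^2-|Q|^2\big|^{1/2}.
\]
With $Z=Q-P$, the identity $|Q|^2-|P|^2=2P\cdot Z+|Z|^2$ gives
\begin{equation}\label{rho}
|Z|^*_{P,\la}\le\vr(P,Q)+\frac{\vr(P,Q)^2}{\la},\qquad
\vr(P,Q)\le2|Z|^*_{P,\la}+\big(2\la|Z|^*_{P,\la}\big)^{1/2}.
\end{equation}
We will use \eqref{norms} and \eqref{rho} without further mention.

A function $v$ is \emph{$(P,\la,d)$-flat at $x_0$} if it is defined on $x_0+E(P,\la,d)$ and
\[
|v(x_0+x)-v(x_0)-P\cdot x|\le\la d\qquad\text{for }x\in E(P,\la,d).
\]
This property is preserved when $\la$ increases.

\begin{lem}\label{slopes}
Let $v$ be $(P,\la,d)$-flat at $x_0$ and $(Q,\la',d')$-flat at $x_1$. If $\la'/\la,\,d'/d\in[1/N,N]$ and $|x_1-x_0|_{P,\la}\le d/2$, then $\vr(P,Q)\le C_N\la$.
\end{lem}

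\begin{proof}
We have $|(P-Q)\cdot x|\le C\la d$ on $E(P,\la,d/2)\cap E(Q,\la',d')$. This set contains $B_{d/C}$, so $|P-Q|\le C\la$. It therefore contains $E(P,\la,d/C)$, so $|P-Q|^*_{P,\la}\le C\la$.
\end{proof}

\section{A priori estimates}

In this section $N\ge1$ is a parameter, and constants depend only on $n$ and $N$. The exponent $\kappa>0$ depends only on $n$; it may be decreased finitely many times.

\subsection{H\"older estimates in thin ellipsoids}

Let $0<\de\le1$ and $0\le\ep\le1/2$. Write $x=(x',x_n)$, $z=(y,t)=(x'/\de,x_n)$ and $E_r=\{x:|z|<r\}$. Assume that $g$ is continuous on $\R^n$ and
\begin{equation}\label{metric}
\big||\xi|_{g(x)}^2-|\xi|^2\big|\le\ep\,(|\xi'|^2+\de^2\xi_n^2),\qquad x,\xi\in\R^n.
\end{equation}
Comparison with two constant metrics gives
\begin{equation}\label{dist}
\big|d_g(x,\bar x)^2-|x-\bar x|^2\big|\le\ep\de^2|z-\bar z|^2.
\end{equation}
Let $u\in C(\ov E_1)$ be an absolute minimizer in $E_1$ with
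\begin{equation}\label{thin}
u(x)=x_n+\de^2w(z),\qquad|w|\le N.
\end{equation}
These hypotheses are invariant under the \emph{reflection} $u\mapsto-u(x',-x_n)$, with $g$ reflected as well. Using balls of radius $\de/8$, we see that $u$ is $C$-Lipschitz in $E_{7/8}$.

\begin{lem}\label{cone}
There is $c>0$ with the following property. Let $0<\sigma<R\le1$, $x\in E_{R-\sigma}$ and $0<\eta\le c\sigma^2$. Put $K=\{\bar x\in\ov E_R:d_g(x,\bar x)\le\eta\}$ and $S=(\max_Ku-u(x))/\eta$. Then $u\le u(x)+Sd_g(x,\cdot)$ on $K$.
\end{lem}

\begin{proof}
The point $x+(1-\de^2/2)\eta e_n$ lies in $K$, so $S\ge1-C_1\de^2/\eta$. By comparison with cones, it suffices to consider $\bar x\in K\cap\partial E_R$. Let $\ell=d_g(x,\bar x)$. Since $|\bar t-t|\le2\eta\le\sigma/2$, we have $|\bar y-y|\ge\sigma/2$. Thus $\ell^2\ge(1-\de^2/2)(\bar t-t)^2+\sigma^2\de^2/8$, and
\[
u(\bar x)-u(x)\le|\bar t-t|+2N\de^2\le\ell+C\de^2-\frac{\sigma^2\de^2}{32\eta}.
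\]
For small $c$ this is at most $\ell-C_1\de^2\le S\ell$.
\end{proof}

The next proof iterates a Harnack inequality down to a small scale, as in \cite{S2}.

\begin{lem}\label{holder}
If $\ep$ is small, then $|w(z)-w(\bar z)|\le C|z-\bar z|^\kappa$ in $B_{3/4}$.
\end{lem}

\begin{proof}
We first find $\theta\in(0,1/2)$ such that $0\le w\le1$ and $\de,\ep\le\theta$ imply $\osc_{B_\theta}w\le1-\theta$. Fix a small $\eta$ admissible in Lemma \ref{cone} for $N=R=1$ and $\sigma=1/2$. Let $o(1)$ refer to $\de,\ep\to0$. By \eqref{dist},
\[
d_g(x,\bar x)=\bar t-t+\de^2\Big(\frac{|\bar y-y|^2}{2(\bar t-t)}+o(1)\Big)\qquad\text{if }\bar t-t\ge\eta/5.
\]
For $z\in B_{1/2}$, write the slope in Lemma \ref{cone} as $S=1+\de^2(W(z)-w(z))/\eta$. A point $\bar z$ realizing $\max_Ku$ has $\bar t=t+\eta+O(\de^2)$, and so
\begin{equation}\label{h1}
W(z)\le w(\bar z)-\frac{|\bar y-y|^2}{2\eta}+o(1).
\end{equation}
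For every $\bar z\in B_1$ with $\bar t-t=s\eta$ and $1/5\le s\le4/5$, Lemma \ref{cone} gives
\begin{equation}\label{h2}
w(\bar z)\le(1-s)w(z)+sW(z)+\frac{|\bar y-y|^2}{2s\eta}+o(1).
\end{equation}

By reflection we may assume $w(0)\le1/2$. Applying \eqref{h2} at $z=0$, we get $w\le0.9$ for $\eta/4\le t\le\eta/2$ and $|y|^2\le\eta/20$. At $z=(0,-2\eta/3)$, \eqref{h1} then yields $W(z)\le1-1/40+o(1)$. Applying \eqref{h2} at this point, we get $w\le0.99$ in a fixed ball about $0$. This proves the claim.

Now fix a center in $E_{3/4}$, and put $r_0=1/(32N)$ and $\de_0=8N\de$. For $i=0$ we have $\osc(u-x_n)\le\de_i^2r_i$ on the ellipsoid with this center and semiaxes $(\de_ir_i,r_i)$. While $\de_i\le\theta$, the rescaled claim passes this bound on to
\[
r_{i+1}=\theta^2r_i,\qquad\de_{i+1}=\theta^{-1}\sqrt{1-\theta}\,\de_i.
\]
Here \eqref{metric} remains valid because $\de_i\ge\de$. Hence the oscillation of $w$ on a ball of radius $r$ is at most $C\max\{r,\de^2\}^\kappa$. It is also at most $Cr/\de^2$, since $u$ is Lipschitz. Together these bounds prove the lemma, with exponent $\kappa/(1+\kappa)$.
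\end{proof}

\subsection{Approximation by infinity harmonic functions}

The following proof uses the discrete comparison argument of Armstrong--Smart \cite{AS} and the patching idea of Crandall--Gunnarsson--Wang \cite{CGW}.

\begin{prop}\label{approx0}
Assume \eqref{metric} and \eqref{thin} with $\ep$ small. Let $v$ be infinity harmonic in $E_{2/3}$ with $v=u$ on the boundary. Then $|u-v|\le C\ep^\kappa\de^2$ in $E_{1/2}$.
\end{prop}

\begin{proof}
Write $v=x_n+\de^2w_v$. Affine functions are infinity harmonic, so $|w_v|\le N$. For $z,z_0\in\partial B_{2/3}$ we have $|z-z_0|^2=2z_0\cdot(z_0-z)$. By Lemma \ref{holder}, the affine functions $w(z_0)\pm C(s^\kappa+s^{\kappa-2}z_0\cdot(z_0-z))$, $s>0$, are therefore barriers for $w_v$. This gives
\begin{equation}\label{bdry}
|w_v(z)-w(z_0)|\le C|z-z_0|^{\kappa/2},\qquad z\in B_{2/3},\ z_0\in\partial B_{2/3}.
\end{equation}

We may assume $\ep>0$. Let $\eta=\ep^{1/9}$ and $E=\ov E_{2/3}$. Denote by $T^\eta f(x)$ and $T_\eta f(x)$ the supremum and infimum of $f$ over $E\cap\ov B_\eta(x)$. Put $U=T^\eta u$ and $V=T_\eta v$. Split $E$ into $\mathcal I=E_{2/3-\sigma}$ and $\Gamma=E\setminus\mathcal I$, where $\sigma=C\sqrt\eta$ makes Lemma \ref{cone} applicable at radius $2\eta$.

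By \eqref{dist}, the radii of $d_g$-balls and Euclidean balls of size about $\eta$ can be matched in $E$ up to $C\ep\de^2/\eta=C\eta^8\de^2$. As $E$ is convex and $u$ is Lipschitz, Lemma \ref{cone} gives $2T^\eta u\le u+T^{2\eta}u+C\eta^8\de^2$ on $\mathcal I$. Since $T^\eta U=T^{2\eta}u$ and $T_\eta U\ge u$, we obtain the first of the inequalities
\begin{equation}\label{disc}
2U\le T^\eta U+T_\eta U+C\eta^8\de^2,\qquad T^\eta V+T_\eta V\le2V\qquad\text{on }\mathcal I.
\end{equation}
The second follows in the same way from the reflection of $v$, with $\ep=0$. Also, $|\bar x-x|\le\eta$ implies $|\bar t-t|\le\eta-\de^2|\bar y-y|^2/(2\eta)$. So Lemma \ref{holder} and \eqref{bdry} give
\begin{equation}\label{strip}
U-V\le2\eta+C\eta^{\kappa/4}\de^2\qquad\text{on }\Gamma.
\end{equation}

We now make $V$ a strict supersolution. Let $s=V-T_\eta V$ and $\tilde s=\max\{s,\eta^3\}$, and define
\[
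\tilde V(x)=\inf\Big\{V(x_l)+\sum_{i<l}\tilde s(x_i)\Big\}.
\]
The infimum is over chains $x=x_0,\dots,x_l$ in $E$, with steps at most $\eta$, which stop on first entering $\Gamma$. Then $\tilde V\ge V$, and $\tilde V-T_\eta\tilde V=\tilde s$ on $\mathcal I$. By \eqref{disc}, $s$ does not decrease along a chain of steepest descent for $V$ in $\mathcal I$. Hence $\tilde V=V$ on $\Gamma\cup\{s\ge\eta^3\}$.

Any other point reaches this set in at most $C/\eta$ steps. Each step costs $\eta^3$ and raises $V$ by at most $\eta^3$, so $\tilde V\le V+C\eta^2$. If $\de^2\le\eta/(4N)$, then $s\ge\eta-2N\de^2\ge\eta^3$ on $\mathcal I$, and $\tilde V=V$. In either case $|\tilde V-V|\le C\eta\de^2$.

Let $x\in\mathcal I$ and $\bar x\in E\cap\ov B_\eta(x)$. If $\bar x\in\Gamma\cup\{s\ge\eta^3\}$, then $\tilde V(\bar x)=V(\bar x)\le V(x)+s(x)$. Otherwise $\tilde V(\bar x)\le\tilde V(x)+\eta^3$. Thus $T^\eta\tilde V\le\tilde V+\tilde s$ on $\mathcal I$, and $G=\tilde V-\eta\de^2\tilde V^2$ satisfies
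\[
T^\eta G+T_\eta G\le2G-2\eta\de^2\tilde s^2\le2G-2\eta^7\de^2\qquad\text{on }\mathcal I.
\]
For small $\eta$, this and \eqref{disc} give $\sup_{\mathcal I}(U-G)<\sup_E(U-G)$. Hence \eqref{strip} holds on all of $E$, with a larger constant. For $x\in E_{1/2}$,
\[
u(x+2\eta e_n)-v(x)\le(U-V)(x+\eta e_n)\le2\eta+C\eta^{\kappa/4}\de^2.
\]
Lemma \ref{holder} turns this into the upper bound for $u-v$. Reflection gives the lower bound.
\end{proof}

We return to H\"older coefficients. Suppose that $u$ is an absolute minimizer in a ball $B_R$, $R\ge1$, and
\begin{equation}\label{normal}
u(0)=0,\qquad g(0)=I,\qquad|g(x)-g(\bar x)|\le M|x-\bar x|^\beta,\qquad MR\le1/2.
\end{equation}
Parametrize each ray from the origin by arclength:
\[
\Phi(x)=\frac{x}{|x|}\int_0^1|x|_{g(sx)}\,ds,\qquad\hat u=u\circ\Phi^{-1}.
\]
The map $\Phi$ is a homeomorphism onto its image, and $|\Phi(x)-x|\le M|x|^{1+\beta}$.

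\begin{prop}\label{approx}
Suppose that $|\hat u-P\cdot x|\le N\la d$ on $E(P,\la,d)\subset B_{R/2}$, and that
\[
\ep:=Md^\beta\big(1+|P|^2/\la^2\big)
\]
is small. Then some infinity harmonic function $v$ satisfies $|\hat u-v|\le C\ep^\kappa\la d$ on $E(P,\la,d/4)$.
\end{prop}

\begin{proof}
Rotate so that $P=|P|e_n$. Put $m=(|P|^2+\la^2)^{1/2}$, $\de=\la/m$ and $E=E(P,\la,d)$. For $x\in E$,
\[
|g(x)-g(x_ne_n)|\le Md^\beta=\ep\de^2,\qquad|g(x_ne_n)-I|\le M(d/\de)^\beta\le\ep\de.
\]
Let $a(t)=|e_n|_{g(te_n)}$ and $\Psi(x)=(x',\int_0^{x_n}a)$. Then
\begin{equation}\label{straight}
\big||\xi|_{g(x)}^2-|D\Psi(x)\xi|^2\big|\le C\ep\de\,|\xi|\,(\de|\xi|+|\xi'|).
\end{equation}
So the push-forward of $g$ by the $C^1$ diffeomorphism $\Psi$ satisfies \eqref{metric} with $C\ep$ in place of $\ep$.

Taking $\xi=x$ in \eqref{straight}, we find $|x|_{g(sx)}=a(sx_n)|x|+O(\ep\de d)$. With $\bar a=\int_0^1a(sx_n)\,ds$, this gives
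\begin{equation}\label{PhiPsi}
\Phi(x)=\bar ax+O(\ep\de d)=\Psi(x)+O(\ep\de d)\qquad\text{on }E.
\end{equation}
Both maps move points of $E$ by $O(\ep d)$ in the norm $|\cdot|_{P,\la}$. As $m\de=\la$, it follows that $|u\circ\Psi^{-1}-P\cdot x|\le C\la d$ on the closure of $E(P,\la,3d/4)$.

Extend the new metric from this set by nearest point projection. Divide $u\circ\Psi^{-1}$ by $m$ and rescale the long semiaxis to $1$. Since $1-|P|/m\le\de^2$, condition \eqref{thin} holds with a larger $N$. Proposition \ref{approx0} gives $v$ with $|u\circ\Psi^{-1}-v|\le C\ep^\kappa\la d$ on $E(P,\la,3d/8)$. There $v$ is $Cm$-Lipschitz, so \eqref{PhiPsi} allows us to replace $\Psi$ by $\Phi$.
\end{proof}

\subsection{Flatness estimates in the plane}

Identify $\R^2$ with $\mathbb C$. For $b\in\mathbb C$ put
\[
X_b(Q)=\tfrac14D_Q\big(|Q|^2\operatorname{Re}(\bar bQ^2)\big),\qquad
\|b\|_{P,\la}^2=|b|^2+\la^{-2}\big(\operatorname{Im}(\bar bP^2/|P|)\big)^2,
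\]
where $P^2/|P|=0$ for $P=0$. The map $X_1$ is the inverse of the gradient of $\frac34(|x_1|^{4/3}-|x_2|^{4/3})$. Other nonzero $b$ correspond to rotated multiples of this solution. For $\la\le\Lambda$,
\begin{equation}\label{bnorm}
\|b\|_{P,\Lambda}\le\|b\|_{P,\la}\le\frac\Lambda\la\|b\|_{P,\Lambda},\qquad
\|b\|_{Q,\la}\le\Big(1+\frac{2|P-Q|}\la\Big)\|b\|_{P,\la}.
\end{equation}

\begin{lem}\label{model}
If $\vr=\vr(P,Q)\le N\la$, then
\[
|X_b(Q)-X_b(P)|_{P,\la}\le C\la^2\vr\,\|b\|_{P,\la}.
\]
If also $\vr\ge\la/N$, then $|X_b(Q)-X_b(P)|_{P,\la}\ge C^{-1}\la^3\|b\|_{P,\la}$. In particular, the real-linear map $b\mapsto X_b(Q)-X_b(P)$ is invertible for $Q\ne P$.
\end{lem}

\begin{proof}
By rotation, let $P=(\rho,0)$ with $\rho\ge0$, and let $Q=(\xi,\eta)=re^{i\phi}$. The two norms are $(\de^2x_1^2+x_2^2)^{1/2}$ and $(b_1^2+b_2^2/\de^2)^{1/2}$. In orthonormal bases for them, our map has the matrix
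\[
\begin{pmatrix}\de(\xi^3-\rho^3)&\frac12\de^2(3\xi^2\eta+\eta^3)\\[2pt]-\eta^3&\frac12\de(\xi^3+3\xi\eta^2-\rho^3)\end{pmatrix}.
\]
We have $|\eta|\le\vr$, $|\xi-\rho|\le C\de\vr$ and $|\xi|+\rho\le C\la/\de$. So all entries are $O(\la^2\vr)$. The determinant is
\[
\tfrac12\de^2\big[(r^3-\rho^3)^2+r^3\rho^3(1-\cos\phi)^2(2+\cos\phi)\big].
\]
Since $\vr^4\le C[(r^2-\rho^2)^2+r^2\rho^2(1-\cos\phi)^2]$, it is at least $C^{-1}\de^2(r+\rho)^2\vr^4$. If $\vr\ge\la/N$, then $r+\rho\ge\la/(C\de)$, and the determinant is at least $\la^6/C$.
\end{proof}

Let $v$ be infinity harmonic near the closure of an ellipse $E$ centered at $0$, and let $P=Dv(0)$. Set
\[
F_b(x)=x-X_b(Dv(x))+X_b(P).
\]
We say that $v$ has property $\mathcal S(E,\la,k)$ if $F_b$ has no zero in $\ov E\setminus\{0\}$ whenever $\|b\|_{P,\la}\le k$. The next lemma is the key to the endpoint exponent. It rests on the classical linearity of the hodograph equation for $p$-harmonic functions; see \cite{IM}.

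\begin{lem}\label{rouche}
If $F_b$ has no zero on $\partial E$ whenever $\|b\|_{P,\la}\le k$, then $v$ has property $\mathcal S(E,\la,k)$.
\end{lem}

\begin{proof}
Suppose that $F_b(x_1)=0$, where $x_1\in E\setminus\{0\}$ and $\|b\|_{P,\la}\le k$. Then $Dv(x_1)\ne P$. By Theorem \ref{known}(a), there are $p$-harmonic functions $v_p\to v$ in $C^1(\ov E)$, $p>2$. Let $\nu\in(2,4)$ solve $\nu(\nu-1)+(p-1)(\nu-4)=0$, so that $\nu\to4$ as $p\to\infty$. The $C^2$ function $W(Q)=\frac14|Q|^{\nu-2}\operatorname{Re}(\bar bQ^2)$ satisfies
\begin{equation}\label{hodo}
\operatorname{tr}\big(\operatorname{cof}a(Q)\,D^2W(Q)\big)=0,\qquad a(Q)=I+(p-2)\frac{Q\otimes Q}{|Q|^2}.
\end{equation}
Define $F^p_b(x)=x-DW(Dv_p(x))+DW(Dv_p(0))$.

We claim that $F^p_b$ is quasiregular. A symmetric matrix $S$ with $\operatorname{tr}(aS)=0$, or with $\operatorname{tr}((\operatorname{cof}a)S)=0$, obeys $|S|^2\le-C_p\det S$. Away from critical points, $\operatorname{tr}(a(Dv_p)D^2v_p)=0$. So either $D^2v_p=0$ and $DF_b^p=I$, or $D^2v_p$ is invertible and its inverse satisfies the same linear relation \eqref{hodo} as $D^2W(Dv_p)$. In the second case
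\[
DF^p_b=\big((D^2v_p)^{-1}-D^2W(Dv_p)\big)D^2v_p,
\]
and therefore $|DF_b^p|^2\le C_p^2\det DF^p_b$. As $F_b^p\in W^{1,2}_{\rm loc}$, the claim follows.

By Lemma \ref{model}, there are $b_p\to b$ with $F^p_{b_p}(x_1)=0$. For large $p$, the maps $F^p_{tb_p}$, $0\le t\le1$, do not vanish on $\partial E$. Hence $F^p_{b_p}$ has the degree of the identity, namely one. But each zero of a nonconstant quasiregular map contributes at least one to the degree \cite{AIM}, and both $0$ and $x_1$ are zeros.
\end{proof}

\begin{lem}\label{Sgrad}
If $v$ has property $\mathcal S(E,\Lambda,k)$, then for $x\in\ov E$ and $0<\la\le\Lambda$,
\[
\vr(Dv(x),P)\le C\la\Big(1+\frac{|x|_{P,\la}}{k\la^3}\Big).
\]
\end{lem}

\begin{proof}
Assume $\vr=\vr(Dv(x),P)\ge\la$, and choose $b$ with $F_b(x)=0$. Then $\|b\|_{P,\la}\ge\|b\|_{P,\Lambda}>k$. Lemma \ref{model} at scale $\vr$ and \eqref{bnorm} give
\[
|x|_{P,\la}\ge\frac\la\vr|x|_{P,\vr}\ge C^{-1}\la\vr^2\|b\|_{P,\vr}\ge C^{-1}\la^2\vr k.\qedhere
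\]
\end{proof}

We deduce an interior estimate. It is a version of Xu's estimate for almost linear solutions \cite[Section 8]{X}, which he proved by inverse mean curvature flow.

\begin{prop}\label{flat2}
Let $v$ be infinity harmonic with $|v-P\cdot x|\le N\la d$ in $E(P,\la,d)\subset\R^2$. Then, for $x,\bar x\in E(P,\la,d/2)$,
\[
\vr(Dv(x),P)\le C\la,\qquad\vr(Dv(x),Dv(\bar x))\le C\la\big(|x-\bar x|_{P,\la}/d\big)^{1/3}.
\]
\end{prop}

\begin{proof}
Suppose first that $\vr(Dv,P)\le\Lambda$ on $x_0+\ov{E(P,\Lambda,s)}$. By Lemmas \ref{model} and \ref{rouche}, $v(x_0+\cdot)$ has property $\mathcal S(E(P,\Lambda,s),\Lambda,k)$ with $k=s/(C\Lambda^3)$. Lemma \ref{Sgrad}, at the scale $\Lambda(|x|_{P,\Lambda}/s)^{1/3}$, gives
\begin{equation}\label{onethird}
\vr(Dv(x_0+x),Dv(x_0))\le C\Lambda\big(|x|_{P,\Lambda}/s\big)^{1/3},\qquad x\in E(P,\Lambda,s).
\end{equation}
So it suffices to show that $\vr(Dv,P)\le C\la$ in $E(P,\la,2d/3)$.

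Let $\sigma(x)=3/4-|x|_{P,\la}/d$, and let $x_0$ maximize $\sigma\,\vr(Dv,P)$ on $\{\sigma\ge0\}$. Put $\Lambda=2\vr(Dv(x_0),P)$. We may assume $\Lambda\ge\la$. Then \eqref{onethird} applies with $s=\sigma(x_0)d/2$. We have $|Dv(x_0)-P|^*_{P,\Lambda}\ge\Lambda/C$, while
\[
|Dv-Dv(x_0)|^*_{P,\Lambda}\le C\theta^{1/3}\Lambda\qquad\text{on }x_0+E(P,\Lambda,\theta s).
\]
For a small fixed $\theta$, the oscillation of $v-P\cdot x$ on this set is thus at least $\Lambda s/C$. Hence $\sigma(x_0)\Lambda\le C\la$, as required.
\end{proof}

\subsection{Flatness estimates in higher dimensions}

We need a form of the estimate in \cite{O} that is uniform in the shape of the ellipsoid. We derive it from Theorem \ref{known}(c), adapting the selection of scales in \cite[Section 3]{O}.

\begin{prop}\label{flatn}
For $n\ge3$ there is $\alpha_n>0$ with the following property. If an infinity harmonic function is $(P,\la,d)$-flat at $0$ and $0<s\le1/2$, then it is $(Q,Cs^{\alpha_n}\la,sd)$-flat at $0$ for some $Q$ with $\vr(P,Q)\le C\la$.
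\end{prop}

\begin{proof}
By scaling, let $\la=d=1$, and let $v$ have domain $E(P,1,1)$. Put $\sigma(x)=1/2-|x|_{P,1}$. For $0<s\le\sigma(x)$, let $\Lambda(x,s)$ be the infimum of those $\la$ for which $v$ is $(Q,\la,s)$-flat at $x$ with some $Q$. The choice $Q=P$ gives $\Lambda\le2/s$. For $0<\alpha\le\alpha_0/3$ set
\[
K=\sup_{0<s\le\sigma(x)}\sigma(x)\Lambda(x,s)\big(\sigma(x)/s\big)^\alpha.
\]
This is finite, because Theorem \ref{known}(b) and the choice $Q=Dv(x)$ give $\Lambda(x,s)\le C_vs^{\alpha_0/(2+\alpha_0)}$ for small $s$. Let $K'\ge\max\{K,1\}$. Applying Lemma \ref{slopes} on dyadic scales, we see that
\begin{equation}\label{chain}
v\text{ is }\big(Q,2K'\sigma^{-1}(s/\sigma)^\alpha,s\big)\text{-flat at }x\text{, for some $Q$ with }\vr(P,Q)\le\frac{CK'}{\alpha\sigma},
\end{equation}
where $\sigma=\sigma(x)$. So it suffices to find $\alpha$ for which $K$ is bounded independently of $v$ and $P$.

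If there is none, take $\alpha(j)\to0$ and solutions $v_j$, with slopes $P_j$, such that $K_j\ge\alpha(j)^{-3}$. Choose $x_j,s_j$ realizing half of $K_j$. Put $\sigma_j=\sigma(x_j)$ and $\la_j=\Lambda(x_j,s_j)$, and take $Q_j$ from \eqref{chain} with $K'=K_j$. Then $K_j\le4(\sigma_j/s_j)^{1+\alpha(j)}$, and
\[
|x|_{P_j,1}\le C\alpha(j)^{-1}(\sigma_j/s_j)^{\alpha(j)}|x|_{Q_j,\la_j}.
\]
Hence, for fixed $R$, we have $|x|_{P_j,1}=o(\sigma_j)$ on $E(Q_j,\la_j,Rs_j)$.

For large $j$, the definition of $K_j$ now shows that $v_j$ is $(Q,5\la_j,s)$-flat, for some $Q$, at every point of $x_j+E(Q_j,\la_j,Rs_j)$ and for every $s\le Rs_j$. At the center $x_j$ and radius $Rs_j$, Lemma \ref{slopes} gives $\vr(Q,Q_j)\le C\la_j\log R$ for $R\ge2$. By passing through a larger radius, we get $\vr(Q,Q_j)\le C_R\la_j$ at all the above centers when $s\ge s_j/R$.

Rotate so that $Q_j=|Q_j|e_n$, put $\de_j=\la_j(|Q_j|^2+\la_j^2)^{-1/2}$, and define
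\[
w_j(y,t)=\frac{v_j(x_j+x)-v_j(x_j)-Q_j\cdot x}{\la_js_j},\qquad x=s_j(y,t/\de_j).
\]
These functions are locally bounded, and locally equicontinuous by Lemma \ref{holder}. Along a subsequence, $w_j\to w$ locally uniformly and $\de_j\to\de$. We claim that $w$ is affine.

If $\de>0$, the functions $(v_j(x_j+s_j\cdot)-v_j(x_j))/(\la_js_j)$ converge to an entire infinity harmonic function which is $O(R\log R)$ on $B_R$. It is affine by Theorem \ref{known}(b).

Let $\de=0$. The function $w_j$ solves $\langle D^2w_j\,\zeta,\zeta\rangle=0$ with $\zeta=(D_yw_j,\sqrt{1-\de_j^2}+\de_j^2\partial_tw_j)$, so $w$ solves \eqref{limit}. For a fixed rescaled center and radius, the slopes above have the form $Q=Q_j+\la_j(p,\de_jq)$ with $(p,q)$ bounded, and
\[
s_j^{-2}|x|^2_{Q,5\la_j}=|y-pt|^2+25t^2+o(1).
\]
Using $s=6Rs_j$, we obtain the hypothesis of Theorem \ref{known}(c) with $C_0=30$. This proves the claim.

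Thus $w=p\cdot y+qt$. For large $j$, $v_j$ is then $(Q_j+\la_j(p,\de_jq),\la_j/2,s_j)$-flat at $x_j$. This contradicts the definition of $\la_j$.
\end{proof}

\section{H\"older continuity of the gradient}

Fix a point of $\Omega$. By an affine change of variables and a normalization of $u$, we may assume that this point is $0$, that \eqref{normal} holds, and that $u$ has a small Lipschitz constant $\sigma_0$ in $B_R$. We may take $R$ as large as we wish and then $M$ as small as we wish. This can be done uniformly for points in a compact set.

For both theorems we will find slopes $P_j$ and scales $d_j\to0$, with $d_j/d_{j+1}$ bounded, such that
\begin{equation}\label{goal}
|\hat u-P_j\cdot x|\le C\la_jd_j\ \text{ in }B_{d_j},\qquad|P_{j+1}-P_j|\le C\la_j.
\end{equation}
Here $\la_j$ decreases geometrically, $d_j^\beta\le\la_j$, and $\la_j\le C\mu(d_j)$, where $\mu(r)=r^\gamma$ for Theorem \ref{T2}. Since $|\Phi(x)-x|\le|x|^{1+\beta}$, it follows that $u$ is differentiable at $0$ and
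\[
|u(x)-Du(0)\cdot x|\le C|x|\mu(|x|).
\]
Comparing such expansions at two points $x,y$ on a ball of radius $|x-y|$ gives $|Du(x)-Du(y)|\le C\mu(|x-y|)$.

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\la_j=8^{-j}$, $d_j=k_j\la_j^3$ and $\ep_j=Md_j^\beta\la_j^{-2}$, where, with $\kappa$ from Proposition \ref{approx},
\[
k_j=\begin{cases}\la_j^{2/\beta-3},&\beta<2/3,\\(1+j)^{-12/\kappa},&\beta=2/3,\\\frac12\big(1+\la_j^{(3\beta-2)\kappa/8}\big),&\beta>2/3.\end{cases}
\]
In each case $k_0=1$, $k_j/k_{j+1}\le C_\beta$, $\ep_{j+1}\le\ep_j\le M$, and $\la_j\le C\mu(d_j)$ with $q=4/\kappa$. Moreover, given any constant $C_\beta'$, for small $M$ we have
\begin{equation}\label{budget}
k_j\ge\big(1+C'_\beta\,\ep_j^{\kappa/8}\big)k_{j+1}\qquad\text{for all }j.
\end{equation}
Indeed, in the three cases $\ep_j^{\kappa/8}$ is at most $M^{\kappa/8}$ times $1$, $(1+j)^{-1}$ and $\la_j^{(3\beta-2)\kappa/8}$, respectively.

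We construct infinity harmonic functions $v_j$ near $\ov E_j$, where $E_j=E(P_j,\la_j,d_j)$, $P_j=Dv_j(0)$ and $|P_j|\le1$, such that
\begin{itemize}
\item[(a)] $|\hat u-v_j|\le C_*\ep_j^\kappa\la_jd_j$ on $E_j$, with an absolute constant $C_*$;
\item[(b)] $v_j$ has property $\mathcal S(E_j,\la_j,k_j)$.
\end{itemize}

For $j=0$, apply Proposition \ref{approx} with $P=0$, $\la=\sigma_0$ and $d=32$. This gives $v_0$ in $B_8$ satisfying (a), with $|Dv_0|\le C\sigma_0$ in $B_4$. If $\sigma_0$ is a small absolute constant, then $|P_0|\le1/2$, and $|X_b(Dv_0)-X_b(P_0)|<1\le|x|$ on $\partial E_0$ for $|b|\le1$. So (b) follows from Lemma \ref{rouche}.

Suppose that $v_j$ has been constructed. Write $P=P_j$, $\la=\la_{j+1}$ and $d=d_{j+1}$. The ellipse $E(P,\la,32d)$ lies in $E_j$. On it, (b) and Lemma \ref{Sgrad} give
\begin{equation}\label{old}
\vr(Dv_j,P)\le C\la.
\end{equation}
For small $M$, the error in (a) is at most $\la d$. Hence
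\begin{equation}\label{uflat}
|\hat u-P\cdot x|\le N\la d\qquad\text{on }E(P,\la,32d),
\end{equation}
with an absolute constant $N$. Proposition \ref{approx} gives $v_{j+1}$ on $E(P,\la,8d)$, where it satisfies the inequality in (a).

On this set $|v_{j+1}-v_j|\le C_\beta\ep_j^\kappa\la d$, and Proposition \ref{flat2} applies to both functions. Interpolating between $C^0$ and $C^{1,1/3}$, in coordinates in which the ellipse is a disc, we get $|Dv_{j+1}-Dv_j|^*_{P,\la}\le C_\beta\ep_j^{\kappa/4}\la$ on $E(P,\la,2d)$. Thus
\begin{equation}\label{close}
\vr(Dv_{j+1},Dv_j)\le\zeta\la\quad\text{on }E(P,\la,2d),\qquad\zeta:=C_\beta\ep_j^{\kappa/8}.
\end{equation}
We take $M$ so small that $\zeta$ is small. In particular $P'=P_{j+1}$ satisfies $\vr(P,P')\le\zeta\la$. This preserves the bound $|P_{j+1}|\le1$ and gives $\ov E_{j+1}\subset E(P,\la,2d)$.

It remains to prove (b) for $v_{j+1}$. By Lemma \ref{rouche}, it suffices to exclude that
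\[
x=X_b(Q')-X_b(P'),\qquad x\in\partial E_{j+1},\quad Q'=Dv_{j+1}(x),\quad\|b\|_{P',\la}\le k_{j+1}.
\]
Put $Q=Dv_j(x)$ and $\tilde x=X_b(Q)-X_b(P)$. Apply the first part of Lemma \ref{model} to the pairs $(P,P')$ and $(Q,Q')$. By \eqref{old} and \eqref{close},
\[
|x-\tilde x|_{P,\la}\le C\zeta\la^3k_{j+1}=C\zeta d.
\]
So $|\tilde x|_{P,\la}\ge d/2$, and the same lemma forces $\vr(P,Q)\ge\la/C$. Its second part now provides $b'$ with
\[
X_{b'}(Q)-X_{b'}(P)=x-\tilde x,\qquad\|b'\|_{P,\la}\le C\zeta k_{j+1}.
\]
Then $x=X_{b+b'}(Q)-X_{b+b'}(P)$. On the other hand, by \eqref{bnorm} and \eqref{budget},
\[
\|b+b'\|_{P,\la_j}\le\|b+b'\|_{P,\la}\le(1+C\zeta)k_{j+1}\le k_j.
\]
This contradicts (b) for $v_j$ and completes the induction. Estimates \eqref{uflat} and \eqref{close} give \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $d_j=s^j$ and $\la_j=d_j^\gamma$, with $s$ small. We show that $\hat u$ is $(P_j,\la_j,d_j)$-flat at $0$, where $P_0=0$ and $\vr(P_j,P_{j+1})\le C\la_j$. This is true for $j=0$.

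Assume it for $j$. Then $|P_j|\le C_{s,\gamma}$, so the ellipsoid lies in $B_{R/2}$ if $R$ is large. Since $2\gamma\le\beta$, the number $\ep$ in Proposition \ref{approx} is at most $C_{s,\gamma}M$. For small $M$, the resulting function $v$ is $(P_j,8\la_j,d_j/4)$-flat at $0$. By Proposition \ref{flatn}, it is $(P_{j+1},Cs^{\alpha_n}\la_j,d_{j+1})$-flat at $0$, with $\vr(P_j,P_{j+1})\le C\la_j$.

Fix $s$ so that $Cs^{\alpha_n}\le s^\gamma/2$. Then fix $M$ so that $|\hat u-v|\le\la_{j+1}d_{j+1}/4$. It follows that $\hat u$ is $(P_{j+1},\la_{j+1},d_{j+1})$-flat at $0$. This proves \eqref{goal}.
\end{proof}

In particular, any improvement of the exponent in Proposition \ref{flatn}, which concerns $A=I$ only, carries over to Theorem \ref{T2}.

\section{Optimality}

We recognize absolute minimizers by a standard criterion.

\begin{lem}\label{crit}
Let $u\in C^1(\Omega)$ with $Du\ne0$. Suppose that through each $x_0\in\Omega$ passes an integral curve of $ADu$ which leaves every compact set in both directions, and on which $H(x,Du)\ge H(x_0,Du(x_0))$. Then $u$ is an absolute minimizer.
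\end{lem}

\begin{proof}
Let $x_0\in U\Subset\Omega$ and $\phi=u$ on $\partial U$. Consider the maximal arc of the curve in $U$ through $x_0$, of $g$-length $\ell$. Along it $u$ increases by at least $\ell H(x_0,Du(x_0))^{1/2}$. The function $\phi$ has the same increment, and this is at most $\ell\esup_UH(x,D\phi)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Adding dummy variables, we may assume $n=2$. Write the variables as $(x,t)$.

(i) Take $u=t+|x|^{1+\beta/2}$ and $A=|Du|^{-2}I$. Since $|Du|^2=1+(1+\beta/2)^2|x|^\beta$, we have $A\in C^{0,\beta}$. Also $H(\cdot,Du)\equiv1$, so Lemma \ref{crit} applies.

(ii) We work in a small neighborhood of $0$. Put $y=|x|^{2/3}$, $r=(t^2+y^2)^{1/2}$ and $\ell=\log(1/r)$, and define
\[
h=\tfrac12\ell^{2/3}y-\tfrac13\ell t,\qquad\psi=-\frac{3h_t}{2h_y},\qquad u=t+\frac32\int_0^y\psi(s,t)\,s\,ds.
\]
In the variables $(y,t)$ we have $h_y=\frac12\ell^{2/3}+O(1)$, $h_t=-\frac13\ell+O(1)$, $|D^2h|\le C/r$ and $|D^3h|\le C/r^2$. Therefore
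\[
\psi>0,\qquad\psi^2=\ell^{2/3}+O(1),\qquad|D\psi|\le C\ell^{-1/3}/r,\qquad|D^2\psi|\le C/r^2.
\]
Hence $u$ is $C^1$ in $(x,t)$, with $u_x=\psi|x|^{1/3}\operatorname{sgn}x$ and $u_t=1+O(y)$. This gives the stated lower bound. Set
\[
a=\frac{1+2h}{u_t+\psi^2y},\qquad A=\operatorname{diag}(a,\,a/u_t).
\]

We check that $A\in C^{0,2/3}$. The $y$-derivatives of $u_t$ and of $2h-\psi^2y$ are bounded. In the quotient
\[
a-1=\frac{1-u_t+2h-\psi^2y}{u_t+\psi^2y},
\]
the numerator is $O(\ell r)$, and the denominator is close to $1$ with $y$-derivative $O(\ell^{2/3})$. So $A$ is Lipschitz in $y=|x|^{2/3}$. The $t$-derivatives of $h$, $\psi^2y$ and $u_t$ are $O(\log(1/|t|))$, so $A$ is also $C^{0,2/3}$ in $t$.

By construction, $H(\cdot,Du)=1+2h$ and $ADu=a\,(u_x,1)$. Off the axis $x=0$, the integral curves satisfy $dy/dt=\frac23\psi=-h_t/h_y$. They are the level curves of $h$, and one of these issues forward from each point of the axis. The axis is itself an integral curve, and $h$ increases along it as $t$ decreases. Through a given point, follow a level curve in both directions, and continue backward along the axis if it is reached. Lemma \ref{crit} applies.
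\end{proof}

Finally, we show that ellipticity is needed even for polynomial coefficients. The Martinet fields $X=\partial_x$ and $Y=\partial_y+x^2\partial_z$ on $\R^3$ satisfy H\"ormander's condition.

\begin{prop}
For $A=X\otimes X+Y\otimes Y$, equation \eqref{aron} has a continuous viscosity solution in $\R^3$ such that $Xu$ and $Yu$ are bounded and $u(x,0,0)=c|x|$ with $c>0$. In particular, $u$ is not differentiable at $0$ in the direction $X$.
\end{prop}

\begin{proof}
Let $J=\int_0^\infty(1+9\tau^2)^{-7/6}d\tau$ and $0<c<J$. For $x\ne0$ put $s=z/|x|^3$ and
\[
u=y+|x|f(s),\qquad f(s)=(1+9s^2)^{1/6}\Big(c-\int_0^s(1+9\tau^2)^{-7/6}d\tau\Big).
\]
Then $(1+9s^2)f'=3sf-1$. For $x>0$ this gives
\[
Xu=\frac{f+3s}{1+9s^2},\qquad Yu=3s\,Xu,\qquad Xs=-\frac{3s}x,\qquad Ys=\frac1x.
\]
So $H(\cdot,Du)$ is a bounded function of $s$, and $Xu\,Xs+Yu\,Ys=0$. Thus \eqref{aron} holds for $x>0$, and by symmetry for $x<0$. For $\pm z>0$,
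\[
u=y+(x^6+9z^2)^{1/6}\Big(c\mp J\pm x^4|z|^{-4/3}\int_1^\infty\big(x^6z^{-2}+9\tau^2\big)^{-7/6}d\tau\Big).
\]
Hence $u$ extends continuously to $\R^3$ and is a smooth solution off the $y$-axis. Finally, $u(0,y,z)=y+(c\mp J)|3z|^{1/3}$ for $\pm z>0$. No $C^1$ function touches $u$ from above or below at a point of the $y$-axis, so $u$ is a viscosity solution there too.
\end{proof}

\end{document}
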